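\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\eps{\varepsilon}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}

\numberwithin{equation}{section}

\begin{document}

\title{Large prime factors of polynomial values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an irreducible polynomial $F\in\Z[t]$ of degree at least two, let $P_F(x)$ be the largest prime dividing $\prod_{n\le x}F(n)$. We show that $P_F(x)>x^{1+1/(\log\log x)^{10}}$ for all large $x$. The best bound previously known in arbitrary degree, proved by Tenenbaum in 1990, was $x\exp((\log x)^{\alpha})$ for $\alpha<2-\log 4=0.61\ldots$. The proof uses no exponential sums. We run Chebyshev's argument conditionally on the small prime factors of $F(n)$, and then average with a weight that measures how strongly the subset sums of their logarithms concentrate.
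\end{abstract}

\maketitle

\section{Introduction}

Although an irreducible polynomial $F\in\Z[t]$ of degree $g\ge2$ with no fixed divisor is expected to take infinitely many prime values, it is hard to show that its values have even moderately large prime factors. Write $P^+(m)$ for the largest prime factor of $m$, and put
\[
P_F(x)=P^+\Big(\prod_{n\le x}F(n)\Big).
\]
For a linear polynomial this has order $x$, and in general it should have order $x^g$. How much larger than $x$ can we prove it to be?

The question goes back to Chebyshev, who showed that $P_F(x)/x\to\infty$ for $F=t^2+1$. In low degree one can parametrize the roots of the congruence $F(n)\equiv0\pmod d$ and appeal to bounds for exponential sums. In this way an estimate $P_F(x)\gg x^{1+c}$ was obtained by Hooley~\cite{Hoo} for $t^2+1$, by Heath-Brown~\cite{HB} for $t^3+2$, by Ermoshin~\cite{Erm} for all monic cubics, and by Dartyge~\cite{Dar}, de la Bret\`eche~\cite{Bre} and Dartyge and Maynard~\cite{DM} for certain quartics with small Galois group. We know of no such estimate for any polynomial of degree five or more.

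Chebyshev's theorem was extended to general $F$ by Nagell~\cite{Nag}. In 1952 Erd\H{o}s~\cite{Erd} obtained the lower bound $x(\log x)^{c\log\log\log x}$, which Erd\H{o}s and Schinzel~\cite{ES} later improved to $x\exp\exp(c(\log\log x)^{1/3})$. Since 1990 the record has been the following.

\begin{theorem}[Tenenbaum~\cite{Ten}]\label{tenenbaum}
Let $F\in\Z[t]$ be irreducible of degree at least $2$, and let $\alpha<2-\log4=0.61\ldots$. Then $P_F(x)>x\exp((\log x)^\alpha)$ for all sufficiently large $x$.
\end{theorem}

We replace $(\log x)^\alpha$ by $\log x/(\log\log x)^{10}$. Since $P_F(x)\ll x^g$, this determines $\log(P_F(x)/x)$ up to a power of $\log\log x$, in every degree.

\begin{theorem}\label{main}
Let $F\in\Z[t]$ be irreducible of degree at least $2$. Then
\[
P_F(x)>x^{1+1/(\log\log x)^{10}}
\]
for all sufficiently large $x$. In fact, if $\eps>0$ and $x\ge x_0(F,\eps)$, then $F(n)$ has a prime factor exceeding this bound for at least $x/(\log x)^{\log4-1+\eps}$ positive integers $n\le x$.
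\end{theorem}

The same conclusion follows for every polynomial having a nonlinear irreducible factor. We have not optimized the exponent $10$. The argument does not, however, give $P_F(x)\gg x^{1+c}$, and that problem remains open.

To describe the proof we first normalize $F$. Let $\rho(d)$ be the number of roots of $F$ modulo $d$. Take a positive integer $M$ divisible by $(2g)!$, by $F(0)$, and by the leading coefficient and discriminant of $F$. The integer polynomial $F(M^2t)/F(0)$ is congruent to $1$ modulo $M$, and its roots modulo any prime $p\nmid M$ are simple. After replacing $F$ by this polynomial or its negative, we may assume that the leading coefficient is positive and that
\begin{equation}\label{normal}
\rho(p)=0\quad(p\le2g),\qquad \rho(p^k)=\rho(p)\le g\quad(\text{all }p\text{ and all }k\ge1).
\end{equation}
We return to the original polynomial at the very end.

Let $x$ be a large integer, choose an integer $\nn\in(x,2x]$ uniformly at random, and set $\mm=F(\nn)$. For a positive integer $m$ and an interval $I$, let $m_I$ be the product of the \emph{distinct} primes in $I$ that divide $m$; the symbols $m_{\le w}$ and $m_{>w}$ have the obvious meaning. Our model for $\mm_I$ is
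\[
\rr_I=\prod_{p\in I}p^{X_p},
\]
where the $X_p\in\{0,1\}$ are independent and $\P(X_p=1)=\rho(p)/p$. For upper bounds the model is justified by a theorem of Nair and Tenenbaum~\cite{NT}, which we use in the following form (see the end of Section~\ref{sec:delta}).

\begin{lemma}\label{model}
Let $B\ge1$, and let $G$ be a nonnegative function on the squarefree integers such that $G(pm)\le BG(m)$ whenever $p\nmid m$. Then
\[
\E\, G(\mm_{\le x})\ll_B\E\, G(\rr_{\le x}),
\]
uniformly in $G$ and in $x\ge x_0(F,B)$.
\end{lemma}

Fix the parameters
\begin{equation}\label{param}
L=\log\log x,\quad \delta=L^{-10},\quad u=(\log L)^2,\quad z=x^\delta,\quad y=x/z^{3u}.
\end{equation}
Let $\cB$ be the event that $P^+(\mm)>x^{1+2\delta}$. Call $\mm$ \emph{deficient} if at most $g-2$ of its prime factors, counted with multiplicity, exceed $y$, and let $\cD$ be the event that $\mm$ is deficient. Chebyshev's observation is that the primes above $y$ contribute about $(g-1)\log x$ to $\log\mm$ on average. If $\cB$ never occurs then each of them contributes about $\log x$, and deficient values must be rare.

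To produce deficient values one looks, as in~\cite{Erd,ES,Ten}, for a divisor of $\mm$ close to $x$. The expected number of divisors in $(x/2,x]$ is of order $1$. Unfortunately this expectation should be carried by a proportion $(\log x)^{-c}$ of the values, as it is for ordinary integers~\cite{For}, and so counting those values costs a power of $\log x$.

We avoid this loss by changing the measure. Chebyshev's observation survives conditioning on $\mm_{\le z}$, so we are free to weight by any nonnegative function of $\mm_{\le z}$. The weight we use is
\[
\Phi=\Delta(\mm_{\le z})1_{\mm_{\le z}\le z^u},\qquad\text{where}\quad \Delta(m)=\max_t\#\{d\mid m:t<\log d\le t+1\}
\]
is the Erd\H{o}s--Hooley function. It favours the values that are capable of having many divisors near $x$. On the other hand its mean is only a power of $L$, by the work of Koukoulopoulos and Tao~\cite{KT} as refined by de la Bret\`eche and Tenenbaum~\cite{BT}. After some preparation in Section~\ref{sec:delta}, we prove in Section~\ref{sec:rare} that
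\begin{equation}\label{upper}
\E\,\Phi1_{\cD}\ll uL^{-7.5}+\E\,\Phi1_{\cB},
\end{equation}
and in Section~\ref{sec:notrare} that
\begin{equation}\label{lower}
\E\,\Phi1_{\cD}\ge L^{-7.45}.
\end{equation}
Thus $\cB$ must occur. The gap between the two exponents reflects the numerical fact that $4^{1/3}>19/12$.

There is a parallel with permutations, in which cycles play the role of primes and fixed sets that of divisors. A random permutation has on average one fixed set of size $k$, but this mean is dominated by permutations with unusually many short cycles. In their work on invariable generation, Pemantle, Peres and Rivin~\cite{PPR} and Eberhard, Ford and Green~\cite{EFG} pass to an independent model and gain by discarding those permutations. The treatment in~\cite{EFG} was our starting point. Here the exceptional objects are the ones we want, and we gain by weighting towards them. A truncation of the kind used in those papers still appears, in Lemma~\ref{irregular}.

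\subsection*{Notation}
The letter $p$ always denotes a prime, and $\omega(m)$ is the number of distinct prime factors of $m$. Implied constants may depend on $F$, and $x$ is assumed large in terms of $F$. For each fixed $A$ we have $z^{u^A}=x^{o(1)}$, $z>(\log x)^A$ and $e^{-u}<\delta^A$.

For all but finitely many $p$, the field $\Q[t]/(F)$ has exactly $\rho(p)$ prime ideals of norm $p$. Landau's prime ideal theorem~\cite[Section~8.4]{MV} therefore gives
\begin{equation}\label{landau}
\sum_{p\le w}\rho(p)=\operatorname{li}(w)+O\big(we^{-c\sqrt{\log w}}\big)\qquad(w\ge2).
\end{equation}
We use without comment the consequences
\[
\sum_{p\le w}\frac{\rho(p)\log p}p=\log w+O(1),\qquad
\sum_{p\le w}\frac{\rho(p)}p=\log\log w+c_F+O\Big(\frac1{\log w}\Big),
\]
and $\prod_{p\le w}(1-\rho(p)/p)\asymp1/\log w$. In particular, for $\lambda\ge1$,
\begin{equation}\label{mgf}
\E\,\lambda^{\omega(\rr_{(v,w]})}\ll_\lambda\Big(\frac{\log w}{\log v}\Big)^{\lambda-1}\qquad(2\le v\le w).
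\end{equation}

\section{Divisors are not too concentrated}\label{sec:delta}

For squarefree $m$, $0<\kappa\le1$ and $v\ge e$, define
\[
\Delta_{\kappa,v}(m)=\max_t\sum_{\substack{d\mid m\\ t<\log d\le t+\log v}}\kappa^{\omega(d)}.
\]
Thus $\Delta_{1,e}=\Delta$. Separating the divisors of $pm$ according to whether $p$ divides them, we see that
\begin{equation}\label{sub}
\Delta_{\kappa,v}(m)\le\Delta_{\kappa,v}(pm)\le2\Delta_{\kappa,v}(m)\qquad(p\nmid m).
\end{equation}
We need two facts about these functions in the independent model.

\begin{proposition}\label{delta}
\textup{(a)} We have $\E\,\Delta(\rr_{\le x})\ll L^{5/2}$.

\textup{(b)} Let $0<\kappa\le1$, $s\ge1$ and $\eps>0$, and put
\[
\gamma(s)=\max\big(0,(1+\kappa)^s-1-s\big).
\]
Then, uniformly for $e\le v\le x$,
\[
\E\,\Delta_{\kappa,v}(\rr_{(v,x]})^s\ll_{\kappa,s,\eps}\Big(\frac{\log x}{\log v}\Big)^{\gamma(s)+\eps}.
\]
\end{proposition}

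Part (a) will be deduced from the corresponding statement for ordinary integers. That statement was first proved, with exponent $11/4$, in~\cite{KT}.

\begin{theorem}[de la Bret\`eche--Tenenbaum~\cite{BT}]\label{meandelta}
For large $w$,
\[
\sum_{m\le w}\Delta(m)\ll w(\log\log w)^{5/2}.
\]
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{delta}\textup{(a)}]
For large $w$, let $S(w)$ be the sum of $\Delta(m)/m$ over squarefree $m$ with no prime factor exceeding $w$. Summing over the same $m$, writing $\log m=\sum_{p\mid m}\log p$ and using~\eqref{sub}, we have
\[
\sum_m\frac{\Delta(m)\log m}m\le2S(w)\sum_{p\le w}\frac{\log p}p\le4S(w)\log w.
\]
So the terms with $m>w^8$ make up at most half of $S(w)$. By Theorem~\ref{meandelta} and partial summation,
\begin{equation}\label{Sw}
S(w)\le2\sum_{m\le w^8}\frac{\Delta(m)}m\ll(\log w)(\log\log w)^{5/2}.
\end{equation}

Let $q_1<q_2<\cdots$ be the primes, and let $p_1\le p_2\le\cdots$ be the sequence in which each prime $p$ occurs $\rho(p)$ times. By~\eqref{landau} we have $i=(p_i/\log p_i)(1+O(1/\log p_i))$, and the prime number theorem gives the same formula with $q_i$ in place of $p_i$. Hence
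\[
\eta_i:=|\log p_i-\log q_i|\ll1/\log q_i.
\]
For a finite set $I$ of indices write $p(I)=\prod_{i\in I}p_i$ and $q(I)=\prod_{i\in I}q_i$. As $I'$ runs over the subsets of $I$, the difference $\log p(I')-\log q(I')$ stays in an interval of length $\sum_{i\in I}\eta_i$. So, when $p(I)$ is squarefree,
\[
\Delta(p(I))\le\Big(2+\sum_{i\in I}\eta_i\Big)\Delta(q(I))\le2\Delta(q(I))\prod_{i\in I}(1+\eta_i).
\]

Each squarefree $r$ equals $p(I)$ for exactly $\rho(r)$ sets $I$. Also, for a suitable constant $C$, we have $q_i\le Cp_i$ and
\[
\frac{1+\eta_i}{p_i-\rho(p_i)}\le\frac1{q_i}\Big(1+\frac C{\log q_i}\Big).
\]
It follows, with both sums restricted to squarefree integers, that
\begin{align*}
\E\,\Delta(\rr_{\le x})
&=\prod_{p\le x}\Big(1-\frac{\rho(p)}p\Big)\sum_{P^+(r)\le x}\Delta(r)\prod_{p\mid r}\frac{\rho(p)}{p-\rho(p)}\\
&\ll\frac1{\log x}\sum_{P^+(m)\le Cx}\frac{\Delta(m)}m\prod_{p\mid m}\Big(1+\frac C{\log p}\Big).
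\end{align*}
Expand the last product as a sum over $k\mid m$, and use $\Delta(m)\le2^{\omega(k)}\Delta(m/k)$. The sum over $m$ is then at most
\[
S(Cx)\prod_p\Big(1+\frac{2C}{p\log p}\Big)\ll S(Cx),
\]
and~\eqref{Sw} completes the proof.
\end{proof}

For part (b) we use the moment recursion of Maier and Tenenbaum~\cite{MT}; see~\cite{HT}, and~\cite{Ten} for estimates of this type when $\kappa=1$ and $v=e$. Fix $\kappa$ and $v$, put $h=\log v\ge1$, and for squarefree $m$ and integers $k\ge1$ write
\[
D(m;t)=\sum_{\substack{d\mid m\\ t<\log d\le t+h}}\kappa^{\omega(d)},\qquad
M_k(m)=\frac1h\int_\R D(m;t)^k\,dt.
\]
Then $M_k(1)=1$ and $M_1(m)=(1+\kappa)^{\omega(m)}$. If $t_0-h\le t\le t_0$ then $D(m;t_0)\le D(m;t)+D(m;t+h)$. Raising this to the $k$th power and averaging over $t$ gives
\begin{equation}\label{local}
D(m;t_0)^k\le\frac{2^k}h\int_{t_0-h}^{t_0+h}D(m;t)^k\,dt.
\end{equation}
In particular $\Delta_{\kappa,v}(m)^k\le2^kM_k(m)$.

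\begin{lemma}\label{recursion}
Let $k\ge2$ and $w\ge v$, and let $m$ be squarefree with no prime factor exceeding $w$. For each $p>w$ we have
\[
M_k(pm)\le(1+\kappa)M_k(m)+R_k(m,p),
\]
where $R_k(m,p)\ge0$ and
\[
\sum_{p>w}\frac{R_k(m,p)}p\ll_k\frac{\log v}{\log w}M_1(m)M_{k-1}(m).
\]
\end{lemma}

\begin{proof}
We have $D(pm;t)=D(m;t)+\kappa D(m;t-\log p)$. Since $\kappa\le1$, the binomial theorem gives the first inequality with
\[
R_k(m,p)=\sum_{j=1}^{k-1}\binom kj\frac1h\int_\R D(m;t)^{k-j}D(m;t-\log p)^j\,dt.
\]
By Mertens' estimate, the sum of $(\log p)/p$ over the primes with $\log p$ in any given interval of length $2h$ is $O(h)$. So~\eqref{local} implies, for every $t$, that
\[
\sum_p\frac{\log p}pD(m;t-\log p)^j\ll_k hM_j(m).
\]
Consequently
\[
\sum_{p>w}\frac{R_k(m,p)}p\ll_k\frac h{\log w}\sum_{j=1}^{k-1}M_j(m)M_{k-j}(m).
\]
By H\"older's inequality $\log M_j(m)$ is convex in $j$, so each term of the last sum is at most $M_1(m)M_{k-1}(m)$.
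\end{proof}

\begin{proof}[Proof of Proposition~\ref{delta}\textup{(b)}]
Put $U=\log x/\log v$. For squarefree $m$ with all prime factors in $(v,x]$, define
\[
W(m)=\max_{v\le w\le x}\frac{\log v}{\log w}M_1(m_{\le w}),\qquad
f_k(m)=\frac{M_k(m)}{M_1(m)W(m)^{k-1}}.
\]
(A maximal function like $W$ also governs the argument in~\cite{KT}.) Note that $f_1=1$, that $f_k(1)=1$, and that $W(pm)\ge W(m)$.

Write $\rr_{(v,x]}=p_1\cdots p_\ell$ with $p_1<\dots<p_\ell$, and put $p_0=v$ and $r_i=p_1\cdots p_i$. Let
\[
a_{k,i}=\E\, f_k(r_i)1_{\ell\ge i}.
\]
Suppose that $k\ge2$. If $\ell>i$ then Lemma~\ref{recursion} gives
\[
f_k(r_{i+1})\le f_k(r_i)+\frac{R_k(r_i,p_{i+1})}{M_1(r_i)W(r_i)^{k-1}}.
\]
Condition on $\ell\ge i$ and on the value of $r_i$. For $p>p_i$, the conditional probability that $\ell>i$ and $p_{i+1}=p$ is at most $g/p$. By Lemma~\ref{recursion} with $w=p_i$, the conditional expectation of the last term above (taken to be zero if $\ell=i$) is
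\[
\ll_k\frac{\log v}{\log p_i}\cdot\frac{M_{k-1}(r_i)}{W(r_i)^{k-1}}
=\frac{\log v}{\log p_i}\cdot\frac{M_1(r_i)}{W(r_i)}f_{k-1}(r_i)\le f_{k-1}(r_i).
\]
Thus $a_{k,i+1}\le a_{k,i}+O_k(a_{k-1,i})$. As $a_{1,i}\le1$ and $a_{k,0}=1$, induction on $k$ gives $a_{k,i}\ll_k(i+1)^{k-1}$. The random variable $Z=f_k(r_\ell)/(\ell+1)^{k+1}$ therefore satisfies
\[
\E Z\le\sum_{i\ge0}\frac{a_{k,i}}{(i+1)^{k+1}}\ll_k1.
\]
Since $M_1(r_\ell)\le UW(r_\ell)$, we have
\begin{equation}\label{pointwise}
\Delta_{\kappa,v}(r_\ell)\le2M_k(r_\ell)^{1/k}\le2(UZ)^{1/k}(\ell+1)^2W(r_\ell).
\end{equation}

It remains to estimate the moments of the last two factors. By~\eqref{mgf}, $\E(\ell+1)^{2k}\ll_k\E2^\ell\ll U$. Rounding $\log w/\log v$ up to a power of $e$ in the definition of $W$, and using~\eqref{mgf} again, we find for $\sigma\ge1$ that
\[
\E\, W(r_\ell)^\sigma\ll_\sigma\sum_{0\le j\le1+\log U}e^{-j\sigma}e^{j((1+\kappa)^\sigma-1)}\ll_\sigma(1+\log U)U^{\gamma(\sigma)}.
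\]
Take $k>2s$ and define $\sigma$ by $1/s=2/k+1/\sigma$. H\"older's inequality applied to~\eqref{pointwise} gives
\[
\E\,\Delta_{\kappa,v}(r_\ell)^s\ll_{k,s}U^{2s/k}(1+\log U)U^{\gamma(\sigma)}.
\]
Since $\sigma\to s$ as $k\to\infty$, the result follows on taking $k$ large.
\end{proof}

We end the section by explaining how Lemma~\ref{model} is read off from~\cite{NT}.

\begin{proof}[Proof of Lemma~\ref{model}]
Let $F$ be irreducible with no fixed prime divisor, as ours is by~\eqref{normal}. The theorem of Nair and Tenenbaum (see also~\cite[Theorem~1]{Hen}) provides $\eps_0=\eps_0(g)>0$ with the following property. If $H\ge0$ satisfies
\[
H(ab)\le\min\big(A^{\Omega(a)},A'a^{\eps_0}\big)H(b)
\]
for all coprime $a,b$, where $\Omega$ counts prime factors with multiplicity, then for $x\ge x_0(F,A,A')$ we have
\[
\sum_{x<n\le2x}H(F(n))\ll_{A,A'}x\prod_{p\le x}\Big(1-\frac{\rho(p)}p\Big)\sum_{m\le x}\frac{H(m)\rho(m)}m.
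\]
Apply this with $H(m)=G(m_{\le x})$, which is admissible because $B^{\omega(a)}\ll_Ba^{\eps_0}$. For a given squarefree $r$, the sum of $\rho(m)/m$ over the $m\le x$ with $m_{\le x}=r$ is at most
\[
\prod_{p\mid r}\frac{\rho(p)}{p-1}\le\prod_{p\mid r}\frac{\rho(p)}{p-\rho(p)}
=\P(\rr_{\le x}=r)\prod_{p\le x}\Big(1-\frac{\rho(p)}p\Big)^{-1}.\qedhere
\]
\end{proof}

\section{Without large primes, deficient values are rare}\label{sec:rare}

The inequality~\eqref{upper} is an average of the following conditional form of Chebyshev's argument.

\begin{proposition}\label{chebyshev}
Uniformly for $a\le z^u$,
\[
\P(\cD\text{ and }\mm_{\le z}=a)\ll u\delta\,\P(\mm_{\le z}=a)+\P(\cB\text{ and }\mm_{\le z}=a).
\]
\end{proposition}

The conditioning is handled by a standard sieve estimate.

\begin{lemma}\label{sieve}
Let $q$ be a positive integer, and let $w\ge3$ and $s\ge1$ satisfy $qw^{2s}\le x$. Let $\cP$ be a set of primes, none of which exceeds $w$ or divides $q$. Then
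\[
\P(q\mid\mm,\text{ and }p\nmid\mm\text{ for all }p\in\cP)
=\big(1+O(e^{-s})\big)\frac{\rho(q)}q\prod_{p\in\cP}\Big(1-\frac{\rho(p)}p\Big).
\]
\end{lemma}

\begin{proof}
Write $V$ for the product, so that $V\gg1/\log w$. Fix one of the $\rho(q)$ roots of $F$ modulo $q$, and consider the $n\in(x,2x]$ in that residue class. If $d$ is a product of distinct primes of $\cP$, then $d\mid F(n)$ for $x\rho(d)/(qd)+O(\rho(d))$ of these $n$. Since $\rho(p)\le\min(g,p/2)$, this is a sieve problem of bounded dimension. By the fundamental lemma~\cite[Lemma~6.3]{IK}, the number of these $n$ for which $F(n)$ has no prime factor in $\cP$ is
\[
\big(1+O(e^{-s})\big)\frac{xV}q+O\Big(\sum_{d\le w^s}\rho(d)\Big),
\]
with $d$ restricted as before. The sum is at most
\[
w^s\prod_{p\le w}\Big(1+\frac{\rho(p)}p\Big)\ll w^s\log w\ll\frac{(\log w)^2}{w^s}\cdot\frac{xV}q\ll e^{-s}\frac{xV}q.\qedhere
\]
\end{proof}

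\begin{proof}[Proof of Proposition~\ref{chebyshev}]
We may assume that $a$ is squarefree, that its prime factors are at most $z$, and that $\rho(a)>0$, since otherwise $\mm_{\le z}=a$ is impossible. Let $\cP$ be the set of primes $p\le z$ not dividing $a$. Lemma~\ref{sieve} with $q=a$, $w=z$ and $s=u$ gives
\begin{equation}\label{Pa}
\P(\mm_{\le z}=a)=(1+O(\delta))\frac{\rho(a)}a\prod_{p\in\cP}\Big(1-\frac{\rho(p)}p\Big)\gg\frac{\rho(a)}{a\log x}.
\end{equation}
Write $\P_a$ and $\E_a$ for probability and expectation conditional on $\mm_{\le z}=a$.

Consider first a prime power $p^k\le y$. Since $ayz^{2u}\le x$, we may apply Lemma~\ref{sieve} in the same way with $q=\operatorname{lcm}(a,p^k)$. Dividing by~\eqref{Pa}, we get
\[
\P_a(p^k\mid\mm)=
\begin{cases}
(1+O(\delta))\rho(p)p^{-k}&\text{if }p>z,\\
(1+O(\delta))p^{1-k}&\text{if }p\mid a,\\
0&\text{otherwise.}
\end{cases}
\]
Hence the sum $T=\sum_{p^k\le y,\ p^k\mid\mm}\log p$ satisfies
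\begin{equation}\label{ET}
\E_aT\le(1+O(\delta))(\log x+O(1))+O(\log a)\le(1+O(u\delta))\log x.
\end{equation}

Next let $\cE$ be the event that $p^k\mid\mm$ for some $p$ and $k$ with $p\le y<p^k$. For $p\le y$, the least power $p^*$ of $p$ exceeding $y$ is at least $\max(y,p^2)$. Counting residue classes, the probability that both $a$ and $p^*$ divide $\mm$ is at most $g\rho(a)(1/p^*+1/x)$. Summing over $p\le y$ and using~\eqref{Pa}, we obtain
\begin{equation}\label{PE}
\P_a(\cE)\ll a(\log x)\big(y^{-1/2}+y/x\big)\ll z^{-2u}\log x\le\delta.
\end{equation}

Now let $J$ be the number of prime factors of $\mm$ exceeding $y$, with multiplicity. Since $\mm\asymp x^g$ and $y=x^{1-o(1)}$, we have $J\le g$. Moreover
\[
g\log x+O(1)=\log\mm\le T+J(1+2\delta)\log x+(g+1)(\log x)1_{\cE\cup\cB}.
\]
Taking expectations and using~\eqref{ET} and~\eqref{PE}, we deduce that
\begin{equation}\label{EJ}
\E_a(g-1-J)\le O(u\delta)+(g+1)\P_a(\cB).
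\end{equation}

The variable $g-1-J$ is negative only when $J=g$. In that case the part of $\mm$ composed of primes up to $y$ is $O(x^g/y^g)=O(z^{3gu})$, so $\mm$ has no prime factor in $(z^{4gu},x^{1/4}]$. Add the primes of this interval to $\cP$, and apply Lemma~\ref{sieve} with $q=a$, $w=x^{1/4}$ and $s=1$. Comparing with~\eqref{Pa}, we find that
\[
\P_a(J=g)\ll\prod_{z^{4gu}<p\le x^{1/4}}\Big(1-\frac{\rho(p)}p\Big)\ll u\delta.
\]
Since $1_{\cD}\le(g-1-J)+1_{J=g}$, this and~\eqref{EJ} give $\P_a(\cD)\ll u\delta+\P_a(\cB)$.
\end{proof}

\begin{corollary}\label{corupper}
We have $\E\,\Phi1_{\cD}\ll uL^{-7.5}+\E\,\Phi1_{\cB}$.
\end{corollary}

\begin{proof}
Multiply the inequality of Proposition~\ref{chebyshev} by $\Delta(a)$ and sum over $a\le z^u$. This gives $\E\,\Phi1_{\cD}\ll u\delta\,\E\,\Phi+\E\,\Phi1_{\cB}$. By~\eqref{sub}, Lemma~\ref{model} and Proposition~\ref{delta}(a), we have $\E\,\Phi\le\E\,\Delta(\mm_{\le x})\ll L^{5/2}$.
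\end{proof}

\section{Deficient values are not rare}\label{sec:notrare}

What remains is the lower bound~\eqref{lower}, which holds whether or not $\cB$ occurs.

\begin{proposition}\label{many}
For large $x$ we have $\E\,\Phi1_{\cD}\ge L^{-7.45}$.
\end{proposition}

Put
\[
\kappa=4^{1/3}-1=0.58740\ldots,
\]
so that $\gamma(3)=0$ in Proposition~\ref{delta}(b). Call $d$ \emph{admissible} if it is squarefree, $x/2<d\le x$, and $P^+(d)\le x^{3/4}$. We study the weighted count
\[
N=\sum_{\substack{d\mid\mm\\ d\text{ admissible}}}\kappa^{\omega(d_{>z})}.
\]
The factor $\kappa^{\omega(d_{>z})}$ damps the influence of the primes above $z$, which $\Phi$ does not see. We first bound $\E N$ from below, and then show that almost all of it comes from deficient values.

\begin{lemma}\label{mean}
We have $\E N\gg\delta^{1-\kappa}\ge L^{-4.2}$.
\end{lemma}

\begin{proof}
If $d\le x$ then $(x,2x]$ contains a complete set of residues modulo $d$, so $\P(d\mid\mm)\ge\rho(d)/x$. Consider the integers $d=bp_1p_2$ with
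\[
b\le x^{1/10}\text{ squarefree},\qquad x^{1/4}<p_1\le x^{1/3},\qquad\frac x{2bp_1}<p_2\le\frac x{bp_1}.
\]
Here $x^{1/2}<p_2\le x^{3/4}$, so these integers are distinct and admissible. Summing over $p_2$ and then over $p_1$ with the help of~\eqref{landau}, we get
\[
\E N\gg\frac1{\log x}\sum_{b\le x^{1/10}}f(b),\qquad\text{where}\quad f(b)=\frac{\mu(b)^2\rho(b)\kappa^{\omega(b_{>z})}}b.
\]
Put $w=x^{1/30}$. The sum of $f(b)$ over all $b$ with no prime factor exceeding $w$ is
\[
S=\prod_{p\le z}\Big(1+\frac{\rho(p)}p\Big)\prod_{z<p\le w}\Big(1+\frac{\kappa\rho(p)}p\Big)\asymp\delta^{-\kappa}\log z=\delta^{1-\kappa}\log x.
\]
The sum of $f(b)\log b$ over the same $b$ is at most
\[
S\sum_{p\le w}\frac{\rho(p)\log p}p\le\frac{S\log x}{20}.
\]
So at least half of $S$ comes from $b\le x^{1/10}$, and the lemma follows.
\end{proof}

Let $\cR$ be the event that
\[
\omega\big(\mm_{(w^{1/u},w]}\big)\le\log L\qquad\text{for all real }w\in(1,x].
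\]
On $\cR$ we have, for every $w\in(1,x]$,
\begin{equation}\label{smooth}
\log\mm_{\le w}\le\log L\sum_{j\ge0}u^{-j}\log w\le u\log w.
\end{equation}

\begin{lemma}\label{irregular}
We have $\E N1_{\cR^c}\ll L^{-6}$.
\end{lemma}

\begin{proof}
Put $x_i=x^{u^{-i}}$ and $I_i=(x_{i+2},x_i]$. Every interval $(w^{1/u},w]$ with $2\le w\le x$ lies in some $I_i$ with $0\le i\le L$. Thus if $\cR$ fails then $e^{10\omega(\mm_{I_i})}>L^{10}$ for some such $i$. Since $N\le\Delta(\mm_{\le x})$, Lemma~\ref{model} gives
\[
\E N1_{\cR^c}\ll L^{-10}\sum_{0\le i\le L}\E\,\Delta(\rr_{\le x})e^{10\omega(\rr_{I_i})}.
\]
By~\eqref{sub} and independence, each summand is at most
\[
\E\,\Delta(\rr_{\le x}/\rr_{I_i})\cdot\E\,(2e^{10})^{\omega(\rr_{I_i})}.
\]
The first factor is $O(L^{5/2})$ by Proposition~\ref{delta}(a). The second is $u^{O(1)}$, because $\sum_{p\in I_i}\rho(p)/p\le2\log u+O(1)$. The total is $\ll L^{-6.5}u^{O(1)}\ll L^{-6}$.
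\end{proof}

A value with an admissible divisor need not be deficient. If it is not, however, it has a prime factor $p$ very close to $x$. The closer $p$ is to $x$, the less the sieve can tell us about the other prime factors of $\mm$, but the fewer of them we need to know in order to bound $N$. This is the only step that requires $g\ge2$.

\begin{lemma}\label{nondeficient}
We have $\E N1_{\cR\setminus\cD}\ll L^{-4.5}$.
\end{lemma}

\begin{proof}
Fix a constant $C\ge1$ such that $\mm\le Cx^g/2$ always, and put $w_i=\exp(u^i)$. Define sets of primes
\[
\cQ_3=\{p:1\le Cx/p\le w_3\},\qquad\cQ_i=\{p:w_{i-1}<Cx/p\le w_i\}\quad(i\ge4).
\]

Suppose that $\cR$ holds, that $\cD$ fails, and that $N>0$. Then we can write $\mm=p_1\cdots p_{g-1}m'$ with primes $y<p_1\le\dots\le p_{g-1}$. An admissible divisor $d$ of $\mm$ is coprime to these primes, so it divides $m'$, and
\begin{equation}\label{cofactor}
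1\le m'/d\le C(x/p_1)^{g-1}\le(Cx/p_1)^{g-1}.
\end{equation}
Hence $1\le Cx/p_1\le Cz^{3u}$. It follows that $p_1\in\cQ_i$ for some $i\ge3$ satisfying
\begin{equation}\label{irange}
u^i\le4u^2\log z.
\end{equation}
For such $i$ we have $w_{i+1}=x^{o(1)}$.

By~\eqref{cofactor} we have $m'/d\le w_{i+1}$. So the prime factors of $d$ exceeding $w_{i+1}$ are exactly those of $m'$, and do not depend on $d$. Thus $d$ is determined by $d_{\le w_{i+1}}$, which is a divisor of $\mm_{\le w_{i+1}}$ lying in a fixed interval of the form $(t/2,t]$. Since $\cR$ holds, $\mm$ has at most $4\log L$ distinct prime factors in $(w_{i-3},w_{i+1}]$, and therefore
\[
N\le\Delta(\mm_{\le w_{i+1}})\le L^{4\log2}\Delta(\mm_{\le w_{i-3}}).
\]
Also $\mm_{\le w_{i-3}}\le w_{i-2}$ by~\eqref{smooth}. We conclude that
\begin{equation}\label{triple}
\E N1_{\cR\setminus\cD}\le L^{4\log2}\sum_i\sum_{p\in\cQ_i}\sum_{a\le w_{i-2}}\Delta(a)\,\P\big(p\mid\mm\text{ and }\mm_{\le w_{i-3}}=a\big),
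\end{equation}
where $i\ge3$ runs over the range~\eqref{irange}. All the primes $p$ occurring here exceed $\sqrt x$.

We claim that the sum over $a$ is $O(L^{5/2}/p)$. If $i=3$ then $w_{i-3}=e$, and only $a=1$ contributes because $\mm$ is odd. The claim then holds because $\P(p\mid\mm)\le g(1/p+1/x)\ll1/p$. If $i\ge4$ then
\[
ap\,w_{i-3}^2\le Cx\,\frac{w_{i-2}w_{i-3}^2}{w_{i-1}}\le x.
\]
So, for each possible value $a$ of $\mm_{\le w_{i-3}}$ in the sum, Lemma~\ref{sieve} applies with $q=ap$, $w=w_{i-3}$ and $s=1$. It shows that the probability in~\eqref{triple} is $\ll p^{-1}\P(\rr_{\le w_{i-3}}=a)$, and the claim follows from Proposition~\ref{delta}(a).

Finally, Mertens' estimate gives $\sum_{p\in\cQ_i}(\log p)/p\ll u^i$. Hence, by~\eqref{irange},
\[
\sum_i\sum_{p\in\cQ_i}\frac1p\ll\sum_i\frac{u^i}{\log x}\ll u^2\delta.
\]
Thus~\eqref{triple} is $\ll u^2L^{4\log2+5/2-10}$, and $4\log2+5/2-10<-4.7$.
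\end{proof}

\begin{proof}[Proof of Proposition~\ref{many}]
Lemmas~\ref{mean}, \ref{irregular} and~\ref{nondeficient} together show that
\begin{equation}\label{mainmass}
\E N1_{\cR\cap\cD}\gg\delta^{1-\kappa}.
\end{equation}
Suppose that $\cR$ holds. Then $\mm_{\le z}\le z^u$ by~\eqref{smooth}, so $\Phi=\Delta(\mm_{\le z})$. If $d$ is an admissible divisor of $\mm$, then $d_{>z}$ divides $\mm_{(z,x]}$ and lies in $(x/(2z^u),x]$. This range is covered by at most $u+2$ intervals of the form $(t,tz]$. Given $d_{>z}$, there are at most $\Delta(\mm_{\le z})$ choices for $d_{\le z}$. Therefore
\[
N1_{\cR}\le(u+2)\Phi\Psi,\qquad\text{where}\quad\Psi=\Delta_{\kappa,z}(\mm_{(z,x]}).
\]
By~\eqref{mainmass} and H\"older's inequality,
\begin{equation}\label{holder}
\delta^{1-\kappa}\ll u\,(\E\,\Phi1_{\cD})^{2/3}(\E\,\Phi\Psi^3)^{1/3}.
\end{equation}

Apply Lemma~\ref{model} to $G(m)=\Delta(m_{\le z})\Delta_{\kappa,z}(m_{>z})^3$, for which we may take $B=8$ by~\eqref{sub}. In the model the two factors are independent. By Proposition~\ref{delta}, with $v=z$, $s=3$ and $\eps=0.001$ in part (b), we get
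\[
\E\,\Phi\Psi^3\ll\E\,\Delta(\rr_{\le z})\cdot\E\,\Delta_{\kappa,z}(\rr_{(z,x]})^3\ll L^{5/2}\delta^{-0.001}=L^{2.51}.
\]
Substituting this into~\eqref{holder} gives
\[
\E\,\Phi1_{\cD}\gg u^{-3/2}L^{-15(1-\kappa)-1.255}.
\]
Since $1-\kappa<0.4126$, we have $15(1-\kappa)+1.255<7.444$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Comparing Corollary~\ref{corupper} with Proposition~\ref{many}, we find that
\[
\E\,\Phi1_{\cB}\gg L^{-7.45}.
\]
In particular $\cB$ occurs. To bound its probability, fix $s>1$. By Lemma~\ref{model} and Proposition~\ref{delta}(b), now applied to $\Delta=\Delta_{1,e}$, we have
\[
\E\,\Phi^s\ll_s\E\,\Delta(\rr_{(e,x]})^s\ll_s(\log x)^{2^s-1-s+(s-1)^2}.
\]
H\"older's inequality gives $\E\,\Phi1_{\cB}\le(\E\,\Phi^s)^{1/s}\P(\cB)^{1-1/s}$, and so
\[
\P(\cB)\gg_sL^{-8s/(s-1)}(\log x)^{-(2^s-1-s)/(s-1)-(s-1)}.
\]
As $s\to1$ we have $(2^s-1-s)/(s-1)\to\log4-1$. Thus, for each $\eps>0$ and all large integers $x$, at least $x/(\log x)^{\log4-1+\eps/2}$ integers $n\in(x,2x]$ satisfy $P^+(F(n))>x^{1+2\delta}$.

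It remains to undo the normalization. Let $F_0$ be the original polynomial, so that $F(n)$ divides $F_0(M^2n)$. Given a large real number $X$, apply what we have proved with $x=\lfloor X/(2M^2)\rfloor$. The resulting integers $M^2n$ are at most $X$, there are at least $X/(\log X)^{\log4-1+\eps}$ of them, and each satisfies
\[
P^+(F_0(M^2n))>x^{1+2\delta}\ge X^{1+1/(\log\log X)^{10}}.\qedhere
\]
\end{proof}

\end{document}
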